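\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{IntroMain}{Theorem \ref{MainThm}}
\newtheorem*{IntroFlat}{Theorem \ref{FlatThm}}
\newtheorem*{IntroHit}{Theorem \ref{HitchinThm}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mm}{\mathcal M}
\newcommand{\ML}{\mathcal{ML}}
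\newcommand{\sSL}{\mathsf{SL}}
\newcommand{\sPSL}{\mathsf{PSL}}
\newcommand{\sSU}{\mathsf{SU}}
\newcommand{\sSO}{\mathsf{SO}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Min}{Min}

\title{Convexity of harmonic map energy, earthquakes and shear coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed oriented surface of genus $g\geq 2$, and fix a homotopy class of maps from a closed Riemannian manifold to $S$. We prove that the square root of the least energy in this class is a convex function of the hyperbolic structure on $S$, along every earthquake path and in every system of shear coordinates. Convexity persists when the Dirichlet integrand is replaced by any convex Lagrangian. As an application, flat $(2+1)$-dimensional spacetimes are parameterized by their initial singularity and the conformal structure of one constant mean curvature slice. The convexity is special to rank one: for every $n\geq 3$ it fails, for a suitable domain, along a twist flow on the $\sSL(n,\R)$-Hitchin component.
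\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many uniqueness theorems in Teichm\"uller theory come from the convexity of geodesic length functions. Lengths are convex along earthquake paths, by Kerckhoff \cite{Ker}, and along Weil--Petersson geodesics, by Wolpert \cite{Wolp87}. A closed geodesic is a harmonic map from a circle, and Tromba \cite{Tro} and Yamada \cite{Yam} extended the second statement to the energy of harmonic maps from other domains (see also \cite{KT,KWZ1} and the survey \cite{DW}). To our knowledge, the corresponding extension of Kerckhoff's theorem has remained open, even for harmonic diffeomorphisms between surfaces. In this paper we prove it for all domains (Theorem \ref{MainThm}), use it to parameterize flat spacetimes (Theorem \ref{FlatThm}), and show that it does not extend to Hitchin components (Theorem \ref{HitchinThm}).

Let $S$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\Gamma$ and Teichm\"uller space $\Tt(S)$. Let $M$ be a closed connected Riemannian manifold and $\varphi:\pi_1(M)\to\Gamma$ a homomorphism. The \emph{energy} of $X\in\Tt(S)$ is
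\[
\Ee(X)=\inf_f\ \frac12\int_M|df|^2,
\]
where $f:M\to X$ runs over the smooth maps in the homotopy class defined by $\varphi$. When $M$ is $S$ with a conformal structure $J$ and $\varphi$ is the identity, we write $\Ee_J$. This is the function studied by Hitchin \cite{Hit87} and Wolf \cite{Wolf}. More generally, replacing $\frac12|df|^2$ by a convex Lagrangian $L(df)$ (Definition \ref{LagDef}), such as $|df|^p$ with $p\geq1$, gives a function $\Ee_L$.

Each maximal geodesic lamination $\lambda$ defines \emph{shear coordinates}, which identify $\Tt(S)$ with an open convex cone $\Cc(\lambda)$ in a vector space \cite{Bon,Thu}. Every earthquake path is a straight line in one of these cones. A tangent vector $v$ at $X$ is a twisted cohomology class on $S$, and we denote the harmonic representative of $\varphi^*v$ by $\alpha_v$ (Definition \ref{alphaDef}).

\begin{IntroMain}
Let $\lambda$ be a maximal geodesic lamination of $S$.
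\begin{enumerate}
\item For every convex Lagrangian $L$, the function $\Ee_L$ is convex on $\Cc(\lambda)$. If $L$ is homogeneous of degree $p\geq 1$, then $\Ee_L^{1/p}$ is convex.
\item If the image of $\varphi$ is not cyclic, then $\Ee$ is smooth and its Hessian in shear coordinates satisfies
\[
\Hess\Ee(v,v)\geq 2\|\alpha_v\|^2 .
\]
Moreover, $\Hess\sqrt\Ee\,(v,v)>0$ whenever $\varphi^*v\neq0$. In particular, $\Hess\sqrt\Ee$ is positive definite when the image of $\varphi$ has finite index.
\end{enumerate}
\end{IntroMain}

\begin{Remark}
When $M$ is a circle, $\sqrt\Ee$ is a multiple of a length function, and its convexity in shear coordinates is due to Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS} and to Th\'eret \cite{The}. Lengths of certain geodesic graphs along earthquakes are considered by Irmer and Saha \cite{IS}. Along Teichm\"uller geodesics, Kim, Wan and Zhang \cite{KWZ2} study quasi-convexity of energy functions. The exponent $\frac12$ in Theorem \ref{MainThm} cannot be lowered (Remark \ref{SharpRem}). For $\Ee_J$, the norm $\|\alpha_v\|$ is that of Hitchin's $L^2$-metric, up to normalization.
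\end{Remark}

The proof does not compute the Hessian of $\Ee$ directly. Shear coordinates extend holomorphically to $\sSL(2,\C)$-representations, and their imaginary part measures the bending of a pleated surface. We show that $\Ee_L$ is subharmonic along each complex line (Proposition \ref{SubmeanProp}). Since pleated surfaces are $1$-Lipschitz, moving in the imaginary direction does not increase $\Ee_L$. Together, these two facts force convexity in the real direction.

\begin{Remark}
Both ingredients have precedents. Hitchin \cite{Hit87} observed that the Dirichlet energy is a K\"ahler potential on the complex character variety, and Spinaci \cite{Spi} extended this to arbitrary domains. For general $L$ we use a version of Kiselman's minimum principle \cite{Kis}, proved by Wiener--Masani factorization in the spirit of Coifman and Semmes \cite{CS}. It is classical that bending shortens closed geodesics. For length functions on Hitchin components, convexity and domination are the subject of recent work of Gupta \cite{Gup}.
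\end{Remark}

Shear coordinates have one advantage over Weil--Petersson geodesics: the length $\ell_\mu$ of a measured lamination $\mu$ contained in $\lambda$ is \emph{linear} on $\Cc(\lambda)$. Hence the difference $\Ee-\ell_\mu$ is still convex, and $\Ee_J-\ell_\mu$ has a unique critical point (Proposition \ref{LegendreProp}).

This has a Lorentzian meaning. Let $\Mm(S)$ be the space of marked, future complete, flat, maximal globally hyperbolic spacetimes with Cauchy surface $S$. By Mess \cite{Mess}, a point $N\in\Mm(S)$ is determined by its linear holonomy $X\in\Tt(S)$ and a measured lamination $\mu(N)\in\ML(S)$, whose dual tree is the initial singularity of $N$ \cite{BG}. For each $H>0$, the spacetime $N$ has a unique Cauchy surface of constant mean curvature $H$. Let $J_H(N)$ be its conformal structure.

\begin{IntroFlat}
For every $H>0$, the map
\[
\Mm(S)\longrightarrow\Tt(S)\times\ML(S),\qquad N\longmapsto(J_H(N),\mu(N))
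\]
is a mapping class group equivariant homeomorphism.
\end{IntroFlat}

\begin{Remark}
The level sets of cosmological time in $N$ are grafted surfaces \cite{BG}. If they are used in place of constant mean curvature slices, the statement becomes the grafting theorem of Scannell and Wolf \cite{SW}.
\end{Remark}

The energy is also defined on the Hitchin component of representations $\Gamma\to\sSL(n,\R)$ \cite{Hit92}, using equivariant maps to $\sSL(n,\R)/\sSO(n)$. There, earthquakes along simple closed curves are replaced by Goldman's twist flows \cite{Gol}.

\begin{IntroHit}
For every $n\geq3$ there are a closed Riemann surface $M$, a surjection $\varphi:\pi_1(M)\to\Gamma$, and a twist flow line $(\rho_t)_{t\in\R}$ in the $\sSL(n,\R)$-Hitchin component of $S$, such that $t\mapsto\Ee(\rho_t)$ is not convex.
\end{IntroHit}

\begin{Remark}
In these examples $\varphi$ is not an isomorphism. We do not know whether $\Ee_J$ itself is convex along twist flows when $n\geq3$.
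\end{Remark}

\smallskip
\textbf{Organization of the paper:}\ \ Section \ref{FlatSec} sets up energies in terms of flat bundles. In Section \ref{ShearSec} we recall shear coordinates, state Theorem \ref{MainThm}, and, assuming it, deduce its consequences for earthquakes and spacetimes. Section \ref{HitchinSec} contains the counterexamples in higher rank and does not use Theorem \ref{MainThm}. Finally, in Section \ref{ProofSec} we study energies in holomorphic families and prove Theorem \ref{MainThm}.

\section{Flat bundles and harmonic maps}\label{FlatSec}

Throughout, $M$ and $\varphi$ are as in the introduction, and $\widetilde M$ is the universal cover. For $X\in\Tt(S)$, let $\rho_X:\Gamma\to\sSL(2,\R)$ be a lift of the holonomy. It preserves a totally geodesic plane $\HH^2$ in $\HH^3=\sSL(2,\C)/\sSU(2)$.

\subsection{Energies in general}

\begin{Definition}\label{LagDef}
A \emph{convex Lagrangian} is a continuous function $L:\operatorname{Hom}(TM,\R^3)\to[0,\infty)$ such that
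\begin{itemize}
\item $L$ is convex on each fiber,
\item $L(O\xi)=L(\xi)$ for all $O\in\sO(3)$.
\end{itemize}
The \emph{$L$-energy} of a representation $\rho:\Gamma\to\sSL(2,\C)$ is
\[
\Ee_L(\rho)=\inf_f\int_M L(df),
\]
where $f:\widetilde M\to\HH^3$ runs over the smooth $\rho\circ\varphi$-equivariant maps. We set $\Ee_L(X)=\Ee_L(\rho_X)$.
\end{Definition}

The integrand is computed in any orthonormal frame of $T\HH^3$. An equivariant Lipschitz map is a uniform limit of smooth ones whose differentials are bounded and converge almost everywhere. Thus allowing Lipschitz maps does not change the infimum.

\begin{Example}
The Lagrangian $\frac12|\xi|^2$ gives $\Ee$. For $p\geq1$, the $p$-th power of the Hilbert--Schmidt norm, the operator norm or the trace norm of $\xi$ is a convex Lagrangian which is homogeneous of degree $p$.
\end{Example}

\begin{Lemma}\label{ContractLem}
In the definition of $\Ee_L(X)$ it suffices to use maps with values in $\HH^2$. If there is a $1$-Lipschitz map $\HH^2\to\HH^3$ which intertwines $\rho_X$ with $\rho$, then $\Ee_L(\rho)\leq\Ee_L(X)$.
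\end{Lemma}

\begin{proof}
Let $P$ be $1$-Lipschitz. Wherever $f$ and $P\circ f$ are differentiable, $|d(P\circ f)(w)|\leq|df(w)|$ for all $w$. Hence $d(P\circ f)=T\circ df$ for a linear map $T$ of $\R^3$ of norm at most $1$. By the singular value decomposition, $T$ is a convex combination of orthogonal maps, so $L(d(P\circ f))\leq L(df)$. Apply this first to the nearest point projection $\HH^3\to\HH^2$, and then to the given map.
\end{proof}

Let $V\to M$ be the rank two bundle associated to $\rho\circ\varphi$, and $D$ its flat connection. Equivariant maps to $\HH^3$ correspond to Hermitian metrics of determinant one on $V$. We fix one such metric and let the connection vary instead. For an endomorphism $A$, write
\[
A^\pm=\tfrac12(A\pm A^*),\qquad \langle A,A'\rangle=\operatorname{Re}\tr(A^*A').
\]
We use $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ also for the resulting $L^2$-product and norm on forms.

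Any $\sSL(2,\C)$-connection $D'$ on $V$ is uniquely the sum of a unitary connection and a Hermitian $1$-form $\Psi(D')$, and
\begin{equation}\label{affine}
\Psi(D'+A)=\Psi(D')+A^+ .
\end{equation}
For a flat connection, $\Psi$ represents the differential of the equivariant map, with $|df|^2=2|\Psi|^2$. We write $L(\Psi)$ for $L(df)$. Let $\mathcal S$ be the space of smooth traceless Hermitian endomorphisms of $V$. The gauge transformations $e^s$, $s\in\mathcal S$, take the fixed metric to all the others, so
\begin{equation}\label{gaugeinf}
\Ee_L(\rho)=\inf_{s\in\mathcal S}\int_ML\big(\Psi(e^{-s}De^s)\big),\qquad
\Ee(\rho)=\inf_{s\in\mathcal S}\|\Psi(e^{-s}De^s)\|^2 .
\end{equation}

\begin{Lemma}\label{FamilyLem}
Let $\rho_z$ be a holomorphic family of representations, defined for $z$ near $0\in\C^k$, with $\rho_0=\rho$. For small $z$ there are flat connections $D_z$ on $V$ with holonomy $\rho_z\circ\varphi$ and $D_0=D$, whose coefficients are smooth on the product with $M$ and holomorphic in $z$. The derivative of $D_z$ at $0$ represents the pullback by $\varphi$ of the cohomology class tangent to $\rho_z$.
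\end{Lemma}

\begin{proof}
Write $\rho_z$ for $\rho_z\circ\varphi$. Choose a smooth compactly supported function $\chi$ on $\widetilde M$ whose translates sum to $1$, and set
\[
u_z(x)=\sum_{\gamma\in\pi_1(M)}\chi(\gamma^{-1}x)\,\rho_z(\gamma)\rho_0(\gamma)^{-1}.
\]
Then $u_0=I$ and $u_z(\gamma x)=\rho_z(\gamma)u_z(x)\rho_0(\gamma)^{-1}$. For small $z$ we may divide $u_z$ by $\sqrt{\det u_z}$, and we take $D_z=D+u_z^{-1}du_z$. The last claim follows by differentiating the equivariance of $u_z$.
\end{proof}

\subsection{Harmonic maps and harmonic forms}

Write $D=\nabla+\Psi$ with $\Psi=\Psi(D)$. The corresponding equivariant map is \emph{harmonic} when the \emph{tension} $\tau(D)=\nabla^*\Psi$ vanishes. We will use the following classical facts.

\begin{Theorem}[\cite{ES,Har,Sam,SY}]\label{ClassicalThm}
Let $X\in\Tt(S)$.
\begin{enumerate}
\item Each homotopy class of maps $M\to X$ contains a harmonic map $f$. It satisfies $\sup|df|^2\leq C\int_M|df|^2$, where $C$ depends only on $M$.
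\item An equivariant harmonic map $\widetilde M\to\HH^3$ minimizes the energy among equivariant maps.
\item A harmonic map from a connected manifold, whose differential has rank at most one everywhere, takes values in a geodesic.
\item The harmonic map $(S,J)\to X$ homotopic to the identity is a diffeomorphism.
\end{enumerate}
\end{Theorem}

\begin{Definition}\label{alphaDef}
Suppose that the image of $\varphi$ is not cyclic. Take $\rho=\rho_X$, and give $V$ the metric defined by the harmonic map. For $v\in T_X\Tt(S)=H^1(\Gamma,\fsl(2,\R))$, we let $\alpha_v\in\Omega^1(M,\fsl(V))$ be the unique representative of $\varphi^*v$ with $D\alpha_v=0$ and $D^*\alpha_v=0$.
\end{Definition}

\begin{Remark}\label{InjRem}
Non-cyclic subgroups of $\Gamma$ are non-elementary. So in Definition \ref{alphaDef} the representation $\rho_X\circ\varphi$ is irreducible, $\fsl(V)$ has no nonzero parallel section, and $\Ee(X)>0$. If the image of $\varphi$ has finite index, then $\varphi^*$ is injective on $H^1$, by transfer.
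\end{Remark}

\begin{Lemma}\label{ProperLem}
If the image of $\varphi$ has finite index, then $\Ee$ is bounded only on relatively compact subsets of $\Tt(S)$.
\end{Lemma}

\begin{proof}
Each $\gamma\in\Gamma$ has a positive power in the image of $\varphi$. Theorem \ref{ClassicalThm}(1) therefore gives $\ell_\gamma\leq C_\gamma\sqrt{\Ee}$. The total length of a filling family of curves is a proper function \cite{Ker}.
\end{proof}

\section{Shear coordinates and energy}\label{ShearSec}

\subsection{Shearing and bending}

Fix a maximal geodesic lamination $\lambda$. Let $\Hh(\lambda;G)$ be the group of its transverse cocycles with values in an abelian group $G$. The vector space $\Hh(\lambda;\R)$ has dimension $6g-6$. The next theorem collects what we need from the work of Bonahon and Thurston.

\begin{Theorem}[\cite{Bon,Thu}]\label{BonahonThm}
The following hold.
\begin{enumerate}
\item The shearing cocycle is a real analytic diffeomorphism from $\Tt(S)$ onto an open convex cone $\Cc(\lambda)\subset\Hh(\lambda;\R)$.
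\item If the support of $\mu\in\ML(S)$ lies in $\lambda$, then $\ell_\mu$ is linear on $\Cc(\lambda)$, and the earthquake paths of $\mu$ are the lines $t\mapsto\sigma+t\mu$.
\item The shear-bend cocycle is a biholomorphism from an open subset of the $\sPSL(2,\C)$-character variety onto $\Cc(\lambda)+i\Hh(\lambda;\R/2\pi\Z)$, which extends the map in \emph{(1)}. The representation with coordinate $\sigma+i\beta$ is the holonomy of a pleated surface whose induced hyperbolic structure $X$ has coordinate $\sigma$. In particular, a $1$-Lipschitz map $\HH^2\to\HH^3$ intertwines $\rho_X$ with this representation.
\end{enumerate}
\end{Theorem}

\subsection{Convexity and earthquakes}

We can now state the main theorem. Its proof occupies Section \ref{ProofSec}, and we assume it for the rest of the present section.

\begin{Theorem}\label{MainThm}
Let $\lambda$ be a maximal geodesic lamination of $S$.
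\begin{enumerate}
\item For every convex Lagrangian $L$, the function $\Ee_L$ is convex on $\Cc(\lambda)$. If $L$ is homogeneous of degree $p\geq 1$, then $\Ee_L^{1/p}$ is convex.
\item If the image of $\varphi$ is not cyclic, then $\Ee$ is smooth and its Hessian in shear coordinates satisfies
\[
\Hess\Ee(v,v)\geq 2\|\alpha_v\|^2 .
\]
Moreover, $\Hess\sqrt\Ee\,(v,v)>0$ whenever $\varphi^*v\neq0$. In particular, $\Hess\sqrt\Ee$ is positive definite when the image of $\varphi$ has finite index.
\end{enumerate}
\end{Theorem}

Kerckhoff's dichotomy for length functions carries over to energy.

\begin{Corollary}\label{QuakeCor}
Suppose that the image of $\varphi$ is not cyclic, and let $(X_t)_{t\in\R}$ be an earthquake path of $\mu\in\ML(S)$. If $i(\gamma,\mu)>0$ for some $\gamma$ in the image of $\varphi$, then $\sqrt{\Ee(X_t)}$ is strictly convex in $t$. Otherwise it is constant.
\end{Corollary}

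\begin{proof}
Complete the support of $\mu$ to a maximal lamination. If $i(\gamma,\mu)>0$, then $\frac{d}{dt}\ell_\gamma(X_t)$ is strictly increasing \cite{Ker}. It vanishes whenever $\varphi^*\dot X_t=0$, so the latter happens for at most one $t$. At all other times $\sqrt{\Ee(X_t)}$ has positive second derivative.

In the remaining case, all elements of the image have constant length. So the irreducible representations $\rho_{X_t}\circ\varphi$, lifted continuously in $t$, have the same character and are conjugate.
\end{proof}

\begin{Remark}\label{SharpRem}
Let $\mu$ be a simple closed curve for which the first case occurs. Twisting inside a collar gives a $C(1+|t|)$-Lipschitz map $X_0\to X_t$, so $\Ee(X_t)=O(1+t^2)$. For $0<a<\frac12$, the function $\Ee(X_t)^a$ is nonconstant and grows sublinearly in both directions. Hence it is not convex.
\end{Remark}

\subsection{Parameterizations of $\Tt(S)$ and $\Mm(S)$}

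\begin{Proposition}\label{LegendreProp}
Suppose that the image of $\varphi$ has finite index. Then
\[
d\Ee:\Cc(\lambda)\longrightarrow\Hh(\lambda;\R)^*
\]
is a diffeomorphism. For every $\mu\in\ML(S)$ and $c\in\R$, the function $\Ee-c\,\ell_\mu$ has exactly one critical point on $\Tt(S)$, which is its minimum.
\end{Proposition}

\begin{proof}
Fix $\sigma_0\in\Cc(\lambda)$ and a norm on $\Hh(\lambda;\R)$. By Lemma \ref{ProperLem}, the set where $\sqrt\Ee\leq\sqrt{\Ee(\sigma_0)}+1$ is compact, so it lies in an open ball of some radius $R$ about $\sigma_0$. Convexity of $\sqrt\Ee$ then gives
\[
\sqrt{\Ee(\sigma)}\geq|\sigma-\sigma_0|/R\qquad\text{whenever }|\sigma-\sigma_0|\geq R.
\]
Let $l$ be a linear form. On a sublevel set of $\Ee-l$, this estimate bounds $\sigma$, hence $l$, hence $\Ee$. So $\Ee-l$ is proper and attains its minimum. Since $\Hess\Ee$ is positive definite, there is no other critical point. Thus $d\Ee$ is a bijective local diffeomorphism. For the last claim, choose $\lambda$ containing the support of $\mu$ and use Theorem \ref{BonahonThm}(2).
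\end{proof}

We turn to spacetimes. Let $(\cdot,\cdot)$ be the scalar product of $\R^{2,1}$, and view $\HH^2$ as the future unit hyperboloid. Define a cross product by $(a\times b,c)=\det(a,b,c)$. It identifies $\R^{2,1}$ with $\mathfrak{so}(2,1)$. For $\nu\in\HH^2$, the map $w\mapsto\nu\times w$ is the rotation by $\pi/2$ of $T_\nu\HH^2$, and we orient $\HH^2$ accordingly. Write $\R^{2,1}_X$ for $\R^{2,1}$ with the linear action of $\Gamma$ given by $X$, and also for the associated flat bundle.

A spacelike immersion $\psi$ into $\R^{2,1}$, with future unit normal $\nu$, has a shape operator $B$ defined by $d\nu=d\psi\circ B$. Its mean curvature is $H=\frac12\tr B$.

\begin{Theorem}[\cite{Mess,AMT,ABBZ}]\label{MessThm}
A flat maximal globally hyperbolic spacetime with Cauchy surface $S$ is either future complete or past complete. Furthermore:
\begin{enumerate}
\item Holonomy identifies $\Mm(S)$ with the set of pairs $(X,\kappa)$, where $X\in\Tt(S)$ and $\kappa\in H^1(\Gamma,\R^{2,1}_X)$.
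\item There is a homeomorphism $(X,\mu)\mapsto(X,\kappa_\mu)$ from $\Tt(S)\times\ML(S)$ to $\Mm(S)$. For a weighted multicurve $\mu$, consider a map $\HH^2\to\R^{2,1}$ which is locally constant off the lifted leaves, and jumps by $w\,\mathbf n$ when a leaf of weight $w$ is crossed in the direction of its unit normal $\mathbf n$. Then $\kappa_\mu$ is the class of its translation cocycle.
\item Each $N\in\Mm(S)$ has exactly one Cauchy surface of constant mean curvature $H$ for each $H>0$, and none for $H\leq0$.
\end{enumerate}
\end{Theorem}

Represent $v\in T_X\Tt(S)$ by a closed $\R^{2,1}_X$-valued $1$-form $\alpha$. Represent $\kappa$ by $d\psi$, where $\psi:\widetilde S\to\R^{2,1}$ is equivariant for the affine action. By Poincar\'e duality, the pairing
\[
\Omega(v,\kappa)=\int_S(\alpha\wedge d\psi)
\]
is nondegenerate. The identities in the next proof are versions of known ones, going back to Wolpert \cite{Wolp82}, Moncrief \cite{Mon}, and Akutagawa and Nishikawa \cite{AN}; compare also \cite{BS}. We include the computation to fix the signs.

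\begin{Lemma}\label{CMCLem}
The spacetime $N=(X,\kappa_\mu)$ has $J_H(N)=J$ if and only if $X$ is a critical point of $\Ee_J-2H\ell_\mu$.
\end{Lemma}

\begin{proof}
Let $\nu:(\widetilde S,J)\to\HH^2$ be the equivariant harmonic map. To first order, the deformation $v$ changes the covariant derivative $d\nu$ by $\alpha\times\nu$. Since $\nu$ minimizes energy, in an orthonormal frame $e_1,e_2=Je_1$ of a conformal metric we have
\begin{equation}\label{firstvar}
d\Ee_J(v)=\int_S\sum_i\big(\alpha(e_i),\nu\times d\nu(e_i)\big)\,dA .
\end{equation}
In the same way, a unit speed closed geodesic $\gamma$ of $X$ with normal $\mathbf n=\gamma\times\dot\gamma$ satisfies $d\ell_\gamma(v)=\int_\gamma(\alpha(\dot\gamma),\mathbf n)$. By Theorem \ref{MessThm}(2), this says that
\begin{equation}\label{lengthdual}
d\ell_\mu=\Omega(\cdot,\kappa_\mu)
\end{equation}
for weighted multicurves. By continuity, \eqref{lengthdual} holds for all $\mu$.

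The form $\nu\times(d\nu\circ J)$ is closed exactly when $\nu$ is harmonic. So we may define $\psi:\widetilde S\to\R^{2,1}$, up to translation, by
\begin{equation}\label{Kenmotsu}
2H\,d\psi=d\nu-\nu\times(d\nu\circ J).
\end{equation}
It is equivariant for an affine action with some translation class $\kappa$. Equation \eqref{Kenmotsu} says that $H\,d\psi$ is the complex linear part of $d\nu$, which is nowhere zero by Theorem \ref{ClassicalThm}(4). Hence $\psi$ is a conformal spacelike immersion with normal $\nu$. Since $B-H\operatorname{Id}$ is antilinear, and so traceless, its mean curvature is $H$. Also $\nu\times d\nu=(2H\,d\psi-d\nu)\circ J$, and $d\nu$ is exact in twisted cohomology. Thus \eqref{firstvar} becomes
\begin{equation}\label{energydual}
d\Ee_J(v)=\int_S\big(\alpha\wedge(2H\,d\psi-d\nu)\big)=2H\,\Omega(v,\kappa).
\end{equation}
By \eqref{lengthdual} and \eqref{energydual}, the point $X$ is critical if and only if $\kappa=\kappa_\mu$.

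Suppose that $\kappa=\kappa_\mu$. A thin normal neighborhood of $\psi$ defines a flat spacetime with Cauchy surface $S$. Its maximal extension has holonomy $(X,\kappa_\mu)$. As $H>0$, Theorem \ref{MessThm}(3) with time reversed shows that it is not past complete. So it is $N$, and $J_H(N)=J$.

Conversely, suppose that $J_H(N)=J$, and develop the slice of mean curvature $H$. Its Gauss map has Jacobian $\det B$, the negative of its curvature. By Gauss--Bonnet, the orientation defined by its normal is therefore that of $S$. The identity $JB+BJ=2HJ$ shows that the slice and its Gauss map satisfy \eqref{Kenmotsu}. So the Gauss map is harmonic, and \eqref{energydual} holds with $\kappa=\kappa_\mu$.
\end{proof}

\begin{Theorem}\label{FlatThm}
For every $H>0$, the map
\[
\Mm(S)\longrightarrow\Tt(S)\times\ML(S),\qquad N\longmapsto(J_H(N),\mu(N))
\]
is a mapping class group equivariant homeomorphism.
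\end{Theorem}

\begin{proof}
The map is natural, hence equivariant. By Proposition \ref{LegendreProp}, the function $\Ee_J-2H\ell_\mu$ has a unique critical point $X(J,\mu)$, which is a strict minimum. By Lemma \ref{CMCLem}, our map is a bijection whose inverse is $(J,\mu)\mapsto(X(J,\mu),\mu)$ in Mess's coordinates.

The function $\Ee_J(X)-2H\ell_\mu(X)$ is jointly continuous in $(J,\mu,X)$. Take a small closed ball about $X(J,\mu)$. For $(J',\mu')$ close to $(J,\mu)$, the minimum of $\Ee_{J'}-2H\ell_{\mu'}$ on this ball is attained in the interior, so it is attained at $X(J',\mu')$. Thus the inverse map is continuous. Since $\Tt(S)\times\ML(S)$ is a topological manifold, invariance of domain completes the proof.
\end{proof}

\section{Hitchin representations and marked graphs}\label{HitchinSec}

Let $Y_n$ be the space of scalar products of determinant one on $\R^n$, which we identify with their Gram matrices. The group $\sSL(n,\R)$ acts by $g\cdot Q=(g^{-1})^TQg^{-1}$, and we take $o=I$ as base point. The geodesics through $o$ are the curves $s\mapsto e^{sU}$, with $U$ symmetric and traceless. We normalize the distance so that $d(Q,g\cdot o)^2$ is the sum of the squared logarithms of the singular values of $g:(\R^n,o)\to(\R^n,Q)$. For $\rho:\Gamma\to\sSL(n,\R)$, the energy $\Ee(\rho)$ is the infimum of $\frac12\int_M|df|^2$ over the $\rho\circ\varphi$-equivariant maps $f:\widetilde M\to Y_n$.

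Fix $X\in\Tt(S)$, and let $j$ be the composition of $\rho_X$ with the irreducible representation $\sSL(2,\R)\to\sSL(n,\R)$. It preserves a totally geodesic hyperbolic plane $\mathbb P\subset Y_n$. The deformations of $j$ are \emph{Hitchin representations}.

Let $\gamma$ be a separating simple closed curve, so that $\Gamma=\Gamma_1*_{\langle\gamma\rangle}\Gamma_2$. If $\eta\in\fsl(n,\R)$ commutes with $\rho(\gamma)$, the corresponding \emph{twist flow line} through $\rho$ is
\begin{equation}\label{twist}
\rho_t=\rho\ \text{ on }\Gamma_1,\qquad \rho_t=e^{t\eta}\rho\, e^{-t\eta}\ \text{ on }\Gamma_2 .
\end{equation}
For $n=2$ this is an earthquake path.

\subsection{Graphs as limits of surfaces}

\begin{Definition}
A \emph{marked graph} $G$ is a finite connected oriented graph in which each edge $e$, from the vertex $e_-$ to the vertex $e_+$, has a weight $w_e>0$ and a label $\gamma_e\in\Gamma$. Its energy is
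\begin{equation}\label{graphenergy}
\Ee_G(\rho)=\inf\sum_e w_e\,d\big(p_{e_-},\rho(\gamma_e)\cdot p_{e_+}\big)^2,
\end{equation}
the infimum being over all choices of a point $p_a\in Y_n$ for each vertex $a$.
\end{Definition}

\begin{Lemma}\label{ThickenLem}
If $\Ee_G(\rho_t)$ is not convex in $t$ for some marked graph $G$, then $\Ee(\rho_t)$ is not convex for some closed Riemann surface $M$ and some surjection $\varphi:\pi_1(M)\to\Gamma$.
\end{Lemma}

\begin{proof}
Pointwise limits of convex functions are convex. Attach to a vertex of $G$ loops of weight $\epsilon$, labelled by generators of $\Gamma$. The energy of the new graph tends to $\Ee_G$ as $\epsilon\to0$. So we may assume that the labels define a surjection $\pi_1(G)\to\Gamma$.

For each vertex $a$, fix a sphere with holes $\Sigma_a$, with one boundary circle for each half-edge at $a$. Give it a metric which is a product near the boundary, with boundary circles of length one. Glue in a flat cylinder of circumference one and length $R/w_e$ for each edge $e$. This gives a closed oriented surface $M_R$ with a collapsing map to $G$, and thus a surjection $\varphi:\pi_1(M_R)\to\Gamma$. Denote its energy by $\Ee_R$. An equivariant map amounts to maps from the pieces to $Y_n$ which agree along the boundary circles, up to $\rho(\gamma_e)$ at the terminal end of the cylinder $e$.

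Maps which are constant on each $\Sigma_a$ and run along geodesics on the cylinders show that $2R\,\Ee_R\leq\Ee_G$.

Conversely, let $f$ be any equivariant map, with energy $E$. Below, the constants $C$ do not depend on $f$ or $R$. Integrating along segments in convex charts, and chaining finitely many charts, gives the Poincar\'e inequality
\[
\int_{\Sigma_a}\int_{\Sigma_a}d(f(x),f(y))^2\leq CE .
\]
So there is a point $p_a$ with $\int_{\Sigma_a}d(f,p_a)^2\leq CE$. The trace inequality for the real function $d(f,p_a)$ then gives $\int_{\partial\Sigma_a}d(f,p_a)^2\leq CE$. The energy of $f$ on the cylinder $e$ is at least
\[
\frac{w_e}{2R}\int_{\R/\Z}d\big(f(\theta,0),f(\theta,R/w_e)\big)^2d\theta .
\]
Summing over $e$ and using Minkowski's inequality, we get $\sqrt{\Ee_G}\leq(\sqrt{2R}+C)\sqrt E$. Hence $2R\,\Ee_R\to\Ee_G$ pointwise as $R\to\infty$.
\end{proof}

\subsection{Pinned points}

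Giving large weights to part of a graph holds one of its vertices in place. Fix a representation $\rho$ and a subgroup $\Lambda\subset\Gamma$. For a marked graph with labels in $\Lambda$ and a distinguished vertex, called the root, let $W(p)$ be the infimum in \eqref{graphenergy} with the root placed at $p$. The function $\sqrt W$ is Lipschitz.

\begin{Definition}
A \emph{$\Lambda$-potential} is a proper function $W$ of this form. Its set of minimum points is denoted by $\Min W$. A point $p\in Y_n$ is \emph{$\Lambda$-pinned} if every neighborhood of $p$ contains $\Min W$ for some $\Lambda$-potential $W$. The set of $\Lambda$-pinned points is denoted by $\mathcal P(\Lambda)$.
\end{Definition}

Let $W,W'$ be potentials and $F:Y_n\times Y_n\to[0,\infty)$ a continuous function. By properness, as $m\to\infty$ we have
\begin{equation}\label{penalty}
\min_{y,y'}\big(mW(y)+mW'(y')+F(y,y')\big)-m\min W-m\min W'\ \longrightarrow\min_{\Min W\times\Min W'}F,
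\end{equation}
and the minimizing pairs approach $\Min W\times\Min W'$.

\begin{Lemma}\label{PinLem}
The set $\mathcal P(\Lambda)$ is closed, convex and $\rho(\Lambda)$-invariant. If $\rho=j$ on a finitely generated non-cyclic subgroup $\Pi\subset\Lambda$, then $\mathcal P(\Lambda)$ contains the convex hull in $\mathbb P$ of the limit set of $\Pi$.
\end{Lemma}

\begin{proof}
Closedness is clear, and invariance follows by conjugating all labels.

For convexity, let $p,p'\in\mathcal P(\Lambda)$ and $0<s<1$. Choose potentials $W,W'$ whose minimum points are close to $p,p'$. Multiply the weights of their graphs by $m$, and join a new root to the two old ones by edges with trivial labels and weights $1-s$ and $s$. The result is the potential
\[
x\longmapsto\min_{y,y'}\big(mW(y)+mW'(y')+(1-s)\,d(x,y)^2+s\,d(x,y')^2\big).
\]
For given $y,y'$, the best $x$ is the point at parameter $s$ on the segment $[y,y']$. By \eqref{penalty}, for large $m$ the minimum points of this potential are close to the point at parameter $s$ on $[p,p']$.

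Finally, let $a_1,\dots,a_k$ generate $\Pi$, and set $W(p)=\sum_i d(p,j(a_i)\cdot p)^2$. This function is convex and real analytic. If it were not proper, it would be bounded on a ray, whose endpoint would be fixed by $j(\Pi)$. This is impossible, since $j(\Pi)$ is irreducible on $\R^n$. If $\Min W$ contained a segment, then by analyticity it would contain a complete geodesic. So $\Min W$ is a single point. This point lies in $\mathbb P$, because the projection to $\mathbb P$ does not increase $W$. Thus $\mathcal P(\Lambda)\cap\mathbb P$ is nonempty, closed, convex and $\Pi$-invariant, and so it contains the convex hull of the limit set.
\end{proof}

\begin{Lemma}\label{DistLem}
Let $\rho_t$ be given by \eqref{twist}. If $\Ee_G(\rho_t)$ is convex for every marked graph $G$, then $t\mapsto d(q,e^{t\eta}\cdot r)^2$ is convex for all $q\in\mathcal P(\Gamma_1)$ and $r\in\mathcal P(\Gamma_2)$.
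\end{Lemma}

\begin{proof}
Take a $\Gamma_1$-potential $W$ and a $\Gamma_2$-potential $W'$ for $\rho$. Multiply the weights of their graphs by $m$, and join the roots by an edge of weight one and trivial label. The energy of this graph at $\rho_t$ is
\[
\min_{y,y'}\big(mW(y)+mW'(y')+d(y,e^{t\eta}\cdot y')^2\big).
\]
Let $m\to\infty$ using \eqref{penalty}, and then let $\Min W$ and $\Min W'$ shrink to $q$ and $r$.
\end{proof}

\subsection{Failure of convexity}

In a suitable orthonormal basis $e_1,\dots,e_n$ of $\R^n$, the irreducible $\fsl(2,\R)$ is spanned by $\sA$, $\sN$ and $\sN^T$, where
\[
\sA e_i=\tfrac{n+1-2i}{2}\,e_i,\qquad \sN e_i=r_ie_{i+1},\qquad r_i=\sqrt{i(n-i)} .
\]
Set $\sB=\frac12(\sN^T+\sN)$ and $\sK=\frac12(\sN^T-\sN)$. Then
\begin{equation}\label{brackets}
[\sB,\sA]=-\sK,\qquad[\sB,\sK]=-\sA,
\end{equation}
and $e^{s\sA}\cdot o$ and $e^{s\sB}\cdot o$ are perpendicular geodesics of $\mathbb P$.

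Let $\gamma=[a,b]$ bound a one-holed torus with standard generators $a,b$, so that $\Gamma_1$ is free on $a$ and $b$. The axes of $\gamma$ and $a$ in $\mathbb P$ have a common perpendicular. After a conjugation, we may assume that $j(\gamma)$ is diagonal and that this perpendicular meets the axis of $\gamma$ at $o$. Then, for some $\delta\neq0$, the element $T=e^{\delta\sB}$ takes the axis of $\gamma$ to the axis of $a$. In particular, $T^{-1}j(a)T$ is diagonal.

Let $\sZ$ be the traceless part of $\sA^2$. For $\epsilon\in\R$, define $\rho$ by
\begin{equation}\label{rhoeps}
\rho=j\ \text{ on }\Gamma_2,\qquad\rho(a)=j(a),\qquad\rho(b)=j(b)\,Te^{\epsilon\sZ}T^{-1}.
\end{equation}
Since $Te^{\epsilon\sZ}T^{-1}$ commutes with $j(a)$, we have $\rho=j$ on $\Pi=\langle a,bab^{-1}\rangle$, which contains $\gamma$. So $\rho$ is a well defined Hitchin representation.

\begin{Proposition}\label{NegEntryProp}
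If $n\geq3$ and $\epsilon>0$ is small, then $\mathcal P(\Gamma_1)$ contains a matrix $Q$ with $Q_{13}<0$.
\end{Proposition}

\begin{proof}
By Lemma \ref{PinLem}, the set $\mathcal P(\Gamma_1)$ contains the axes of $\gamma$ and $bab^{-1}$, and hence the points $o$ and $j(b)T\cdot o$. By invariance it also contains
\[
\rho(b)^{-1}j(b)T\cdot o=Te^{-\epsilon\sZ}\cdot o=e^{-\delta\sB}e^{2\epsilon\sZ}e^{-\delta\sB}.
\]
Write this matrix as $e^{U(\epsilon)}$ with $U(\epsilon)$ symmetric. Then $U(0)=-2\delta\sB$, so $U(0)_{13}=0$. The formula for the derivative of the exponential gives
\[
U'(0)=2\,\phi(\delta\ad\sB)\,\sZ,\qquad\text{where }\phi(x)=x/\sinh x .
\]
By \eqref{brackets}, the matrices $\sA\mp\sK$ are eigenvectors of $\ad\sB$ with eigenvalues $\pm1$. Hence
\[
\sA^2+\sK^2=\tfrac12\big((\sA+\sK)^2+(\sA-\sK)^2\big)
\]
is a sum of eigenvectors with eigenvalues $\pm2$. On the other hand, $\sA^2-\sK^2$ is the symmetrized product of $\sA+\sK$ and $\sA-\sK$, so it commutes with $\sB$. Up to a multiple of the identity, we obtain
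\[
U'(0)=\phi(2\delta)(\sA^2+\sK^2)+(\sA^2-\sK^2).
\]
Therefore $U'(0)_{13}=\frac14(\phi(2\delta)-1)\,r_1r_2<0$, and $U(\epsilon)_{13}<0$ for small $\epsilon>0$. By convexity, $\mathcal P(\Gamma_1)$ contains $Q=e^{sU(\epsilon)}$ for $0\leq s\leq1$. Since $Q_{13}=s\,U(\epsilon)_{13}+O(s^2)$, any small $s>0$ works.
\end{proof}

\begin{Theorem}\label{HitchinThm}
For every $n\geq3$ there are a closed Riemann surface $M$, a surjection $\varphi:\pi_1(M)\to\Gamma$, and a twist flow line $(\rho_t)_{t\in\R}$ in the $\sSL(n,\R)$-Hitchin component of $S$, such that $t\mapsto\Ee(\rho_t)$ is not convex.
\end{Theorem}

\begin{proof}
Take $\rho$ as in \eqref{rhoeps} and $Q$ as in Proposition \ref{NegEntryProp}. Let $\eta$ be the traceless diagonal matrix whose entries are ordered as
\[
\eta_1>\eta_3>\eta_2>\eta_4>\dots>\eta_n,
\]
with first gap $1$ and all other gaps $2$. Define $\rho_t$ by \eqref{twist}. By Lemmas \ref{ThickenLem} and \ref{DistLem}, it is enough to find $r\in\mathcal P(\Gamma_2)$ for which $d(Q,e^{t\eta}\cdot r)^2$ is not convex. Suppose that there is none.

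The point $o$ lies on the axis of $\gamma\in\Gamma_2$. By Lemma \ref{PinLem}, the set $\mathcal P(\Gamma_2)$ contains a ray $ke^{s\sA}\cdot o$, $s\geq0$, which leaves this axis. Here $k$ is the image of a rotation through an angle $\vartheta\notin\frac\pi2\Z$. Put $\xi_m=k(e_1\wedge\dots\wedge e_m)$, and denote the diagonal entries of $\sA$ by $\sA_i$. For fixed $t$, the logarithm of the product of the $m$ largest singular values of $e^{t\eta}ke^{s\sA}:(\R^n,o)\to(\R^n,Q)$ is
\[
s(\sA_1+\dots+\sA_m)+\log|e^{t\eta}\xi_m|_Q+O(e^{-s}).
\]
Since $\sA_m-\sA_{m+1}=1$, summation by parts gives, as $s\to\infty$,
\[
d(Q,e^{t\eta}ke^{s\sA}\cdot o)^2=s^2\tr\sA^2+2s\,\beta(t)+O(1),\qquad\beta(t)=\sum_{m=1}^{n-1}\log|e^{t\eta}\xi_m|_Q .
\]
So $\beta$ is a pointwise limit of convex functions, and is convex.

Let $c=\tan\vartheta\neq0$. Then $k$ is the product of $e^{c\sN}$ and an upper triangular matrix, so $\xi_m$ is a nonzero multiple of $e^{c\sN}(e_1\wedge\dots\wedge e_m)$. In the latter vector, $e_1\wedge\dots\wedge e_m$ has coefficient $1$, and for $m=2$ the coefficient of $e_1\wedge e_3$ is $cr_2\neq0$. Thus, for $m\geq2$, the component of $\xi_m$ of highest $\eta$-weight is nonzero, and all other weights are smaller by at least $2$. The $m$-th term of $\beta$ is therefore affine up to $O(e^{-2t})$ as $t\to+\infty$. For $m=1$ we have
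\[
e^{t\eta}e^{c\sN}e_1=e^{t\eta_1}\big(e_1+\tfrac12c^2r_1r_2\,e^{-t}e_3+O(e^{-3t})\big).
\]
Hence there is an affine function $l$ with
\[
\beta(t)-l(t)=\tfrac12c^2r_1r_2\,\frac{Q_{13}}{Q_{11}}\,e^{-t}+O(e^{-2t}).
\]
A convex function which tends to $0$ at $+\infty$ is nonnegative. This contradicts $Q_{13}<0$.
\end{proof}

\section{Holomorphic families and the proof of Theorem \ref{MainThm}}\label{ProofSec}

We return to $\sSL(2,\C)$ and to the notation of Section \ref{FlatSec}. We first prove a mean value inequality for all convex Lagrangians, then compute the Laplacian of the Dirichlet energy, and finally combine both with bending.

\subsection{The mean value inequality}

A general convex Lagrangian need not have smooth or unique minimizers. The following factorization theorem lets us work with almost minimizers instead.

\begin{Theorem}[Wiener--Masani \cite{WM}; see {\cite[Theorem 8.1.1]{PS}}]\label{WMThm}
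Every smooth map from the boundary of a closed disc to the positive definite Hermitian matrices has the form $ww^*$, where $w$ is smooth and invertible on the closed disc and holomorphic in its interior. There is a unique such $w$ which is positive definite at the center, and it depends smoothly on parameters.
\end{Theorem}

\begin{Proposition}\label{SubmeanProp}
Let $\rho_z$ be a holomorphic family of representations defined near $0\in\C$. Let $F(z)$ be $\Ee_L(\rho_z)$, or $\Ee_L(\rho_z)^{1/p}$ if $L$ is homogeneous of degree $p$. Then $F$ is upper semicontinuous near $0$, and for all small $r>0$,
\[
F(0)\leq\frac1{2\pi}\int_0^{2\pi}F(re^{i\theta})\,d\theta .
\]
\end{Proposition}

\begin{proof}
For a traceless Hermitian $1$-form $\Psi$, let $\mathcal N(\Psi)$ be $\int_ML(\Psi)$ or its $p$-th root, according to the case. The functional $\mathcal N$ is continuous for the uniform norm and invariant under unitary gauge transformations. It is also convex; in the second case it is the Minkowski functional of the convex set $\{\int_ML\leq1\}$.

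Take $D_z$ from Lemma \ref{FamilyLem}, defined on a neighborhood of $\{|z|\leq r\}$. By \eqref{gaugeinf},
\[
F(z)=\inf_{s\in\mathcal S}F(z,s),\qquad\text{where }F(z,s)=\mathcal N\big(\Psi(e^{-s}D_ze^s)\big).
\]
As an infimum of continuous functions, $F$ is upper semicontinuous.

Fix $\epsilon>0$. We claim that there is a smooth loop $s_\theta$ in $\mathcal S$ with
\begin{equation}\label{almostmin}
\int_0^{2\pi}F(re^{i\theta},s_\theta)\,d\theta\leq\int_0^{2\pi}F(re^{i\theta})\,d\theta+3\epsilon .
\end{equation}
The infimum may be taken over a countable $C^1$-dense subset of $\mathcal S$. By monotone convergence, there are $s_1,\dots,s_k$ such that the integral of $\min_iF(re^{i\theta},s_i)$ exceeds that of $F(re^{i\theta})$ by at most $\epsilon$. By uniform continuity, we can cut the circle into finitely many arcs and use a single $s_i$ on each arc, at a further cost of $\epsilon$. Now interpolate smoothly between consecutive choices on short intervals, staying in the convex hull of the $s_i$. The integrand is bounded on this hull and involves no derivative in $\theta$. So this costs at most $\epsilon$ if the intervals are short enough, which proves \eqref{almostmin}.

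At each point of $M$, apply Theorem \ref{WMThm} to the loop $e^{2s_\theta}$ in a unitary frame. By uniqueness, the factor does not depend on the frame. We obtain automorphisms $w_z$ of $V$, smooth on $\{|z|\leq r\}\times M$ and holomorphic in $z$, such that $e^{-s_\theta}w_{re^{i\theta}}$ is unitary. The function $\det w_z$ has no zeros, has modulus one on the circle, and is positive at the center. So it equals $1$.

The connections $w_z^{-1}D_zw_z$ depend holomorphically on $z$. By \eqref{affine}, the forms $\Psi_z=\Psi(w_z^{-1}D_zw_z)$ depend harmonically on $z$, so $\Psi_0$ is the average of the $\Psi_{re^{i\theta}}$. Jensen's inequality and unitary invariance give
\[
F(0)\leq\mathcal N(\Psi_0)\leq\frac1{2\pi}\int_0^{2\pi}\mathcal N(\Psi_{re^{i\theta}})\,d\theta=\frac1{2\pi}\int_0^{2\pi}F(re^{i\theta},s_\theta)\,d\theta .
\]
We conclude by \eqref{almostmin}, letting $\epsilon\to0$.
\end{proof}

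\subsection{The Laplacian of the energy}

The next formula is due to Hitchin \cite{Hit87} for surfaces and to Spinaci \cite{Spi} in general. We give a short proof with our normalizations.

\begin{Proposition}\label{LaplaceProp}
Suppose that the image of $\varphi$ is not cyclic, and let $\rho_z$ be a holomorphic family with $\rho_0=\rho_X$. Then $\Ee(\rho_z)$ is smooth near $0$. If the family has one parameter $z=x+iy$ and is tangent to $v\in T_X\Tt(S)$, then at $z=0$,
\[
\partial_x\Ee=2\langle\Psi,\alpha_v\rangle\qquad\text{and}\qquad\partial_x^2\Ee+\partial_y^2\Ee=2\|\alpha_v\|^2 ,
\]
where $\Psi=\Psi(D)$ is computed in the harmonic metric.
\end{Proposition}

\begin{proof}
Give $V$ the harmonic metric, so that $D=\nabla+\Psi$ with $\nabla^*\Psi=0$. For an $\fsl(V)$-valued $1$-form $A$, in a local orthonormal frame of $M$ we have
\[
D^*A=\nabla^*A+\sum_i[\Psi_i,A_i],\qquad
\tau(D+A)=\nabla^*A^+-\sum_i[A_i^-,\Psi_i+A_i^+].
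\]
The bracket of a Hermitian and a skew-Hermitian matrix is Hermitian, while that of two Hermitian matrices is skew-Hermitian. So the derivative of $\tau$ at $D$ is
\begin{equation}\label{dtension}
A\longmapsto(D^*A)^+ .
\end{equation}

Take $D_z$ from Lemma \ref{FamilyLem}, and consider the smooth map $(z,s)\mapsto\tau(e^{-s}D_ze^s)$. Here $s$ lies in the space of traceless Hermitian endomorphisms of class $C^{2,1/2}$, and the values are of class $C^{0,1/2}$. By \eqref{dtension}, the derivative in $s$ at the origin is $s\mapsto(D^*Ds)^+$. This operator is elliptic and formally self-adjoint, with quadratic form $\|Ds\|^2$. By Remark \ref{InjRem} it is invertible. The implicit function theorem gives a smooth family $s_z$ of solutions of $\tau=0$ with $s_0=0$, and each $s_z$ is smooth by elliptic regularity. By Theorem \ref{ClassicalThm}(2),
\[
\Ee(\rho_z)=\|\Psi(e^{-s_z}D_ze^{s_z})\|^2,
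\]
which is smooth in $z$.

Now suppose that there is one parameter. The derivative of $D_z$ at $0$ is $\alpha_v+D\zeta$ for some section $\zeta$ of $\fsl(V)$. After replacing $D_z$ by $e^{z\zeta}D_ze^{-z\zeta}$, we may assume that
\[
D_z=D+z\alpha_v+z^2\alpha'+O(|z|^3).
\]
Since $D^*\alpha_v=0$, formula \eqref{dtension} shows that $\tau(D_z)=O(|z|^2)$. Hence $s_z=O(|z|^2)$, and by \eqref{affine},
\[
\Psi(e^{-s_z}D_ze^{s_z})=\Psi+(z\alpha_v+z^2\alpha')^++\nabla s_z+O(|z|^3).
\]
As $\langle\Psi,\nabla s_z\rangle=\langle\nabla^*\Psi,s_z\rangle=0$, we find
\[
\Ee(\rho_z)=\|\Psi\|^2+2\langle\Psi,z\alpha_v+z^2\alpha'\rangle+\|(z\alpha_v)^+\|^2+O(|z|^3).
\]
This gives the first derivative. The second term is harmonic in $z$, and the Laplacian of the third is $2\|\alpha_v^+\|^2+2\|(i\alpha_v)^+\|^2=2\|\alpha_v\|^2$.
\end{proof}

\subsection{Bending}

\begin{proof}[Proof of Theorem \ref{MainThm}]
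Let $X$ have shear coordinate $\sigma$, and let $v\in\Hh(\lambda;\R)$. Near a Fuchsian point, the projection from $\operatorname{Hom}(\Gamma,\sSL(2,\C))$ to the $\sPSL(2,\C)$-character variety is a holomorphic submersion. By Theorem \ref{BonahonThm}(3), for small $z=x+iy$ there is therefore a holomorphic family $\rho_z$ with shear-bend coordinate $\sigma+zv$ and $\rho_0=\rho_X$. The pleated surface with holonomy $\rho_{x+iy}$ has induced hyperbolic structure $\sigma+xv$. So Lemma \ref{ContractLem} gives
\begin{equation}\label{bend}
\Ee_L(\rho_{x+iy})\leq\Ee_L(\sigma+xv),\qquad\text{with equality when }y=0 .
\end{equation}

(1) Let $F$ be $\Ee_L$ or $\Ee_L^{1/p}$. By Proposition \ref{SubmeanProp} and \eqref{bend}, the restriction of $F$ to any line in $\Cc(\lambda)$ is upper semicontinuous. Moreover, for all $\sigma$ and $v$ and all sufficiently small $r$,
\begin{equation}\label{realmean}
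F(\sigma)\leq\frac1{2\pi}\int_0^{2\pi}F(\sigma+r\cos\theta\,v)\,d\theta .
\end{equation}
Restrict $F$ to a closed segment, and subtract the affine function which agrees with it at the endpoints. The difference still satisfies \eqref{realmean}, and it attains its maximum on a compact set. If this maximum were positive, then \eqref{realmean} would fail at the last point where it is attained. So the difference is nonpositive, and $F$ is convex.

(2) Smoothness follows from Proposition \ref{LaplaceProp}, applied to the family given by all the shear-bend coordinates near $\sigma$. By \eqref{bend}, the function $y\mapsto\Ee(\rho_{iy})$ has a maximum at $0$, so $\partial_y^2\Ee\leq0$ there. Proposition \ref{LaplaceProp} then gives
\[
\Hess\Ee(v,v)=\partial_x^2\Ee\geq2\|\alpha_v\|^2 .
\]
Since $\Ee(X)=\|\Psi\|^2$, it follows that
\[
\Hess\sqrt\Ee\,(v,v)=\frac{1}{2\sqrt\Ee}\left(\partial_x^2\Ee-\frac{(\partial_x\Ee)^2}{2\Ee}\right)\geq\frac{\|\alpha_v\|^2\|\Psi\|^2-\langle\Psi,\alpha_v\rangle^2}{\|\Psi\|^3}.
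\]

Suppose that $\varphi^*v\neq0$ and that the right side vanishes. Then $\alpha_v$ is a nonzero real multiple of $\Psi$, so $D\Psi=0$. The skew-Hermitian part of this equation says that the values of $\Psi$ at each point commute. Commuting traceless Hermitian $2\times2$ matrices are proportional, so the harmonic map has rank at most one. By Theorem \ref{ClassicalThm}(3) its image lies in a geodesic. This is impossible, since the image of $\varphi$ is non-elementary. Thus $\Hess\sqrt\Ee\,(v,v)>0$. The final claim follows from Remark \ref{InjRem}.
\end{proof}

\begin{Remark}
The proof of part (1) uses no elliptic theory. It applies without change when $M$ is a finite metric graph, with maps which are continuous and smooth on each edge. In particular, the least total weighted length of a graph in a given homotopy class is convex in shear coordinates.
\end{Remark}

\end{document}
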